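# Chains of sheaves, virtual cycles and nested Hilbert schemes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nested Hilbert schemes parametrise chains of rank 1 sheaves on a surface. Gholampour and Thomas computed their virtual cycles in terms of Seiberg-Witten and Carlsson-Okounkov classes. We remove the rank 1 hypothesis. On any smooth projective surface, we reduce all tautological virtual integrals over moduli stacks of semistable chains, of any length and any ranks, to the same classes.

When $p_g>0$ the answer is a closed residue formula. The results apply to every monopole component of Vafa-Witten theory in the stable case.

## 1. Introduction and summary of results

**Overview.** Let $S$ be a smooth connected complex projective surface with canonical bundle $K$. The $\mathbb C^*$-fixed points of its Vafa-Witten moduli spaces [TT1] are chains of torsion-free sheaves
$$E=\big(E_1\xrightarrow{\phi_1}E_2\longrightarrow\cdots\xrightarrow{\phi_{\ell-1}}E_\ell\big).\tag{1.1}$$
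If every $E_i$ has rank 1 then, up to a twist, (1.1) is a point of a nested Hilbert scheme. The comparison theorem of Gholampour-Thomas [GT, Theorems 5 and 5.6] gives the virtual cycle of that scheme:
$$\iota_*\big[S^{[n_0,\dots,n_q]}_{\beta_1,\dots,\beta_q}\big]^{\rm vir}=\prod_{i=1}^qc_{n_{i-1}+n_i}(\mathsf{CO}_i)\ \cap\ \prod_{i=0}^q\big[S^{[n_i]}\big]\times\prod_{i=1}^q[S_{\beta_i}]^{\rm vir}.\tag{1.2}$$
Here $S_{\beta_i}$ is the Hilbert scheme of curves, with universal curve $\mathcal D_i$, and $\mathsf{CO}_i=R\pi_*\mathcal O(\mathcal D_i)-R\mathcal Hom_\pi(\mathcal I_{i-1},\mathcal I_i(\mathcal D_i))$.

Their proof uses a smooth ambient space built from Hilbert schemes of points. In higher rank this is unavailable, since the $E_i$ can be obstructed and unstable. Yet such chains enter Vafa-Witten theory in composite rank, and already in rank 3 when $p_g(S)=0$.

We extend the comparison to chains of all ranks on all surfaces. We add a section $\mathcal O_S\to E_1$ and vary the stability condition until the section generates $E$ generically. The moduli space is then a nested Hilbert scheme. The key point is that, with the section at the *start* of the chain, no higher obstructions appear along the way (Proposition 2.4).

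**Chains.** The *class* $v$ of (1.1) records $r_i=\operatorname{rank}E_i$, $c_1(E_i)\in H^2(S,\mathbb Z)$ and $\operatorname{ch}_2(E_i)$. Put $r(E)=\sum r_i$. Order $\mathbb Q^2$ lexicographically. Fix an ample class $H$, a class $\gamma\in H^2(S,\mathbb Q)$, and parameters $0>\alpha_1>\dots>\alpha_\ell$ in $\mathbb Q^2$. For a sheaf $G$ and a chain $E$ set
$$\delta(G)=\big(H.c_1(G),\ \operatorname{ch}_2(G)+\gamma.c_1(G)\big),\qquad\delta(E)=\sum_i\big(\delta(E_i\otimes K^{-i})+r_i\alpha_i\big).$$
Let $\deg_i(E)$ be the first coordinate of the $i$th summand. Put $\deg=\sum\deg_i$ and $\nu=\delta/r$. A chain of positive rank is *semistable* if $\delta(E')\le\nu(E)\,r(E')$ for all subchains $E'$. Vafa-Witten theory is the case $\gamma=-K/2$, $\alpha_i=(0,-i\epsilon)$.

Let $\mathfrak M_v$ be the derived stack of semistable chains of class $v$. Strictly semistable chains are allowed. Removing one copy of $H^2(\mathcal O_S)$ from the obstructions gives a stack $\mathfrak M_v^\perp$, which equals $\mathfrak M_v$ if $p_g(S)=0$. Both are quasi-smooth.

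**Invariants.** Let $\mathfrak T$ be the derived stack of torsion-free sheaves on $S$, and let $Y$ be any smooth projective variety. A *tautological complex* $F$ is a perfect complex on $\mathfrak T^\ell\times Y$. We write $F(E)$ for its pullback by a family $(E_1,\dots,E_\ell)$. On a product of moduli stacks we use one copy of $\mathfrak T^\ell$ for each factor. Set
$$\chi_Y(X,F):=[Rp_*F]\in K(Y),\qquad p\colon X\times Y\to Y.$$
Section 3 shows this is well defined. On $\mathfrak M_v^\perp$ only the part of $F$ of weight zero under scalar automorphisms contributes, so we assume $F$ has weight zero.

When $\mathfrak M_v^\perp$ is a $\mathbb C^*$-gerbe over a projective scheme $M_v$, virtual Riemann-Roch [FG] gives
$$\operatorname{ch}\chi_Y(\mathfrak M_v^\perp,F)=p_*\big(\operatorname{ch}F\cdot\operatorname{td}T^{\rm vir}_{M_v}\cap[M_v]^{\rm vir}\times[Y]\big).$$
These classes take the place of the pushforward in (1.2).

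**Arbitrary surfaces.** A *framed chain* is a torsion-free chain with a map $\phi_0\colon E_0=\mathcal O_S\to E_1$. For an unframed chain we set $E_0=0$. Let $W_w$ be the moduli space of framed chains $V$ of class $w$ which are generically generated by the framing. Their ranks are $(1,\dots,1,0,\dots,0)$, and $V_i=I_i(D_1+\dots+D_i)$ for the nonzero terms. So $W_w$ is a nested Hilbert scheme $S^{[0,n_1,\dots,n_q]}_{\beta_1,\dots,\beta_q}$, and $W_0$ is a point.

For families of chains $A,B$ put
$$N(A,B)=\sum_{i=0}^{\ell-1}R\mathcal Hom_\pi(A_i,B_{i+1})-\sum_{i=1}^\ell R\mathcal Hom_\pi(A_i,B_i),\tag{1.3}$$
$$\mathsf U(A,B)=(-1)^{\operatorname{rank}N(A,B)}\det N(A,B)\otimes\operatorname{Sym}^\bullet N(A,B)\otimes\operatorname{Sym}^\bullet N(B,A)^\vee.\tag{1.4}$$
Given moduli stacks $X_1,\dots,X_k$ with universal chains $E^1,\dots,E^k$, exactly one of them framed, set
$$\langle X_1,\dots,X_k\rangle=\chi_Y\Big(X_1\times\dots\times X_k,\ F(E^1\oplus\dots\oplus E^k)\otimes\prod_{a<b}\mathsf U(E^a,E^b)\Big).\tag{1.5}$$
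Only finitely many symmetric powers contribute.

**Theorem 1.** *Let $S$ be any smooth projective surface. Let $v$ be a class of positive rank with $\deg v>0$ and $\chi(E_1)>0$.*

- *If $p_g(S)=0$ then*
$$\chi_Y(\mathfrak M_v,F)=\sum(-1)^j\big\langle\mathfrak M_{u_1},\dots,\mathfrak M_{u_j},W_w,\mathfrak M_{u'_1},\dots,\mathfrak M_{u'_k}\big\rangle.\tag{1.6}$$
*The sum is over $j,k\ge0$ and $v=w+\sum u_i+\sum u'_i$ with $w\ne0$,*
$$\nu(v)<\nu(u_1)\le\dots\le\nu(u_j)\quad\text{and}\quad\nu(u'_1)>\dots>\nu(u'_k)\ge\nu(v).$$

- *If $p_g(S)>0$ then*
$$\chi_Y(\mathfrak M_v^\perp,F)=\chi_Y(W_v^\perp,F)+\sum\Big(\langle W_w,\mathfrak M_u^\perp\rangle-\langle\mathfrak M_u^\perp,W_w\rangle\Big).\tag{1.7}$$
*The sum is over $v=u+w$ with $u,w\neq0$ and $\nu(u)\ge\nu(v)$.*

*Both sums are finite, and every $\mathfrak M$ on the right has smaller rank than $v$. Iterating, then applying (1.2), expresses $\operatorname{ch}\chi_Y(\mathfrak M_v^\perp,F)\in A^*(Y)_{\mathbb Q}$ by integrals of Carlsson-Okounkov and tautological classes over products of the $[S^{[n]}]$ and $[S_\beta]^{\rm vir}$, with one factor of $\operatorname{Pic}(S)$ when $p_g(S)>0$.*

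The two inequalities on $v$ are only a normalisation. If $E_1=0$ we relabel, replacing $(E_i,\alpha_i)$ by $(E_{i+1}\otimes K^{-1},\alpha_{i+1})$. We then tensor with a sufficiently ample line bundle $A$, which preserves semistability on replacing $\gamma$ by $\gamma-c_1(A)$.

**Surfaces with $p_g>0$.** Here the recursion can be solved. Suppose all $r_i$ equal $d$. Given $\beta^a_i\in H^2(S,\mathbb Z)$ and $n^a_i\ge0$, for $1\le a\le d$ and $1\le i\le\ell$, let
$$Z=\operatorname{Pic}_{\beta^d_1}(S)\times\prod_{a,i}S^{[n^a_i]}.$$
Let $L^d_1$ be a Poincaré bundle, and let each other $L^a_i$ be a fixed line bundle of class $\beta^a_i$. On $S\times Z$ put
$$V^a_i=\mathcal I^a_i\otimes L^a_1\otimes\dots\otimes L^a_i,\qquad\mathbb E_i=\bigoplus_az_aV^a_i,$$
where the $z_a$ are the standard characters of $(\mathbb C^*)^d$. Set $V^a_0=\mathcal O$ and $n^a_0=0$. Let $T^f$ and $T^m$ be the fixed and moving parts of
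$$\sum_{i=1}^{\ell-1}R\mathcal Hom_\pi(\mathbb E_i,\mathbb E_{i+1})-\sum_{i=1}^\ell R\mathcal Hom_\pi(\mathbb E_i,\mathbb E_i)+\sum_{a\le b,\ a<d}\frac{z_b}{z_a}\,R\pi_*V^b_1.$$
For a rational function of $z$, let $\operatorname{Res}_z$ denote its constant term at $z=\infty$ minus its constant term at $z=0$.

**Theorem 2.** *Suppose $p_g(S)>0$ and $r_1,r_\ell>0$. The following hold in $H^*(Y,\mathbb Q)$.*

- *If the $r_i$ are not all equal then $\operatorname{ch}\chi_Y(\mathfrak M_v^\perp,F)=0$.*

- *If they all equal $d$, twist so that $\deg_iv>0$ for all $i$ and $\chi(E_1)>(d-1)\chi(\mathcal O_S)$. Then $\operatorname{ch}\chi_Y(\mathfrak M_v^\perp,F)$ equals*
$$\sum_{\beta,n}\ \prod{}'\,\mathsf{SW}_{\beta^a_i}\cdot\operatorname{Res}_{z_{d-1}}\cdots\operatorname{Res}_{z_1}\int_Z\ \prod{}'\,c_{n^a_{i-1}+n^a_i}\big(-R\mathcal Hom_\pi(V^a_{i-1},V^a_i)\big)\,\frac{\operatorname{ch}F(\mathbb E)\,\operatorname{td}T^f}{\operatorname{ch}\Lambda_{-1}(T^m)^\vee}.$$
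*The sum is over all $\beta^a_i,n^a_i$ for which $\mathbb E$ has class $v$, and has finitely many nonzero terms. The products $\prod'$ are over $(a,i)\ne(d,1)$.*

In particular these classes do not depend on $(H,\gamma,\alpha)$. For $d=1$ there are no residues, and the case $\ell=2$ is [GT, Theorem 6] paired with $F$. For Vafa-Witten chains, the vanishing statement was proved by a cosection argument in [Th, Theorem 5.23].

**Vafa-Witten invariants.** The diffeomorphism invariance in [GT, Theorem 9] concerns only the contributions of rank 1 chains. We obtain a statement about the whole invariant.

**Theorem 3.** *Consider charges $(r,c_1,c_2)$ and polarisations admitting no strictly semistable Higgs pairs, with $c_1$ algebraic.*

- *On any surface and in any rank, Theorem 1 computes the contribution of every class $v$ to the refined Vafa-Witten invariant of [Th]. If $p_g(S)>0$, so does Theorem 2.*

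- *Let $S,S'$ have $p_g>0$ and positive Kodaira dimension. If an oriented diffeomorphism identifies their canonical $\mathrm{spin}^c$ structures and the chosen charges, then their refined Vafa-Witten invariants agree.*

We do not treat the Joyce-Song pair invariants of [TT2].

**Earlier work.** Formula (1.2) is an input to our proofs. It was applied to rank 1 chains by Laarakker [La] and Arbesfeld-Kool-Laarakker [AKL]. Dominguez-Gholampour [DG] generalised it to a sequence of refined cycles, again in rank 1. Sheshmani-Yau [SY] constructed obstruction theories for certain higher rank chains, and proposed relating them to Vafa-Witten theory by wall crossing.

Reducing rank by means of a section goes back to Thaddeus [Tha]. For a single sheaf on a surface, the case $\ell=1$, it is due to Mochizuki [Mo]; see also Joyce [J] and Kool-Manschot-Thomas [KMT]. That case of Theorem 2 is a K-theoretic variant of [Mo, Theorem 7.5.2], and our contribution is the case $\ell>1$. Feyzbakhsh-Thomas [FT] prove a rank reduction of the same spirit on compact Calabi-Yau 3-folds.

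We cross walls using Halpern-Leistner's localisation theorem [HL], following Karpov-Moreira [KM]. The bracket (1.5) is their K-Hall product. Moving $\alpha$ past its Higgs value to kill obstructions is familiar for chains on curves [GHS]. The trace argument in Proposition 2.4 is modelled on the one for the ADHM equations [Na, Chapter 2].

**Notation.** Projections down $S$ are denoted by $\pi$, and pullbacks are suppressed. The Seiberg-Witten invariant $\mathsf{SW}_\beta$ is $\deg[S_\beta]^{\rm vir}$ if $\beta^2=\beta.K$, and zero otherwise. We call $\beta$ *basic* if $\mathsf{SW}_\beta\ne0$.

## 2. Framed chains

The derived stack of torsion-free chains, framed or not, is the total space of $\bigoplus_{i\ge0}R\mathcal Hom_\pi(E_i,E_{i+1})$ over $\mathfrak T^\ell$. Its tangent complex is
$$\operatorname{Cone}\Big(\bigoplus_{i\ge1}R\mathcal Hom_\pi(E_i,E_i)\xrightarrow{[\,\cdot\,,\phi]}\bigoplus_{i\ge0}R\mathcal Hom_\pi(E_i,E_{i+1})\Big),\tag{2.1}$$
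with K-theory class $N(E,E)$. It has amplitude $[-1,2]$, so the stack is quasi-smooth exactly where $H^2$ of (2.1) vanishes.

Let $X$ be an open substack, or a product of such. The product of all the $\det E_i$ maps $X$ to the derived Picard stack $R\mathcal Pic$. Define
$$X^\perp:=X\times_{R\mathcal Pic}\mathcal Pic,$$
where $\mathcal Pic$ is the classical truncation. Then $X^\perp$ has the same truncation as $X$. Its tangent complex is the fibre of the trace map $T_X\to H^2(\mathcal O_S)[-1]$.

**Stability.** The function $\delta$ is additive, and is positive on nonzero torsion chains. So the usual argument [HuL, Section 1.3] gives Harder-Narasimhan filtrations.

For a framed chain let $\nu_{\max}$ be the largest slope of a nonzero subchain of $(E_1\to\dots\to E_\ell)$. Let $\nu_{\min}$ be the smallest slope of a nonzero torsion-free quotient *which kills the framing*. They are $-\infty$ and $+\infty$ respectively if there are no such chains. For $\tau\in\mathbb Q^2$ define stacks of framed chains of class $v$ by
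$$\mathfrak P^\tau_v:\ \nu_{\max}\le\tau\le\nu_{\min},\qquad\mathfrak P^{\tau-}_v:\ \nu_{\max}<\tau\le\nu_{\min},\qquad\mathfrak P^{\tau+}_v:\ \nu_{\max}\le\tau<\nu_{\min}.$$
These conditions are open, by the proof of [HuL, Proposition 2.3.1] applied to the Quot schemes of the $E_i$. The space $W_v$ is the locus $\nu_{\min}=\infty$.

Write $\theta=\delta-\tau r$. Then $\mathfrak P^\tau_v$ is defined by
$$\theta(E')\le0\ \text{ for subchains }E',\qquad\theta(Q)\ge0\ \text{ for quotients }Q\text{ killing the framing}.\tag{2.2}$$
Making the first inequality strict for $E'\ne0$ gives $\mathfrak P_v^{\tau-}$. Making the second strict for $Q\ne0$ gives $\mathfrak P_v^{\tau+}$.

**Lemma 2.3.** *Fix $v$ and $\tau$. Consider direct sums, of total class $v$, of one framed chain with $\nu_{\min}\ge\tau$ and some semistable chains of slope $\ge\tau$. They form a bounded family, and only finitely many classes occur among their summands.*

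*Proof.* Let $Q$ be the last Harder-Narasimhan factor of the framed summand. If $Q$ kills the framing then $\nu(Q)\ge\tau$. Otherwise the framing generates a subchain $(\mathcal O=\dots=\mathcal O\to0\to\cdots)$ of the semistable chain $Q$. So $\nu(Q)$ is at least one of $\ell$ constants.

Hence the degrees of quotients of the direct sum $E$ are uniformly bounded below, and those of subchains are bounded above. The maximal $\mu$-destabilising subsheaf of $E_i$ generates a subchain whose terms are quotients of it. Its nonzero terms therefore have $H$-slope at least $\mu_{\max}(E_i)$. This bounds $\mu_{\max}(E_i)$, and boundedness follows from [HuL, Theorem 3.3.7].

A summand of $E_i$ is a torsion-free quotient of bounded degree, so the summands are bounded by [HuL, Lemma 1.7.9]. $\square$

Thus all of our stacks have finite type.

**Proposition 2.4.** *The stacks $\mathfrak M_v$ and $\mathfrak M_v^\perp$ are quasi-smooth. If $\tau>0$ then so is $\mathfrak P^\tau_v$. If also $\deg v>0$ then so is $(\mathfrak P^\tau_v)^\perp$.*

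*Proof.* By Serre duality, $H^2$ of the tangent complex of $X^\perp$ at $E$ is dual to the space of
$$\psi_i\in\operatorname{Hom}(E_{i+1},E_i\otimes K)\quad(0\le i<\ell),\qquad\omega\in H^0(K)$$
satisfying
$$\phi_{i-1}\psi_{i-1}-\psi_i\phi_i=\omega\cdot\operatorname{id}_{E_i},\qquad1\le i\le\ell.\tag{2.5}$$
Here $\phi_\ell=\psi_\ell=0$. For $X$ itself we impose $\omega=0$. We must show all solutions vanish. Summing the traces of (2.5) at the generic point of $S$ gives
$$\psi_0\phi_0=r\,\omega,\qquad r=r(E).$$

Suppose first that $\omega\ne0$. Then $E$ is framed. Let $x_i$ be the image of $x_0=1$ in the generic fibre of $E_i$, with $x_{\ell+1}=0$. Induction using (2.5) gives
$$\psi_i(x_{i+1})=(r-i)\,\omega\,x_i.$$
So $x_1,\dots,x_r$ and $\psi_0,\dots,\psi_{r-1}$ are all nonzero. Therefore $E_1,\dots,E_r$ have rank 1 and the other terms vanish. Composing the $\psi_j$ gives injections $E_i\hookrightarrow K^i$. Hence $\deg v\le0$, contrary to assumption.

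So $\omega=0$ and $\psi_0\phi_0=0$. Put $G_i=(\operatorname{im}\psi_i)\otimes K^{-1}\subseteq E_i$. By (2.5), $G=(G_1,\dots,G_\ell)$ is a subchain of $E$. Likewise the sheaves
$$Q_i=E_i/\ker\psi_{i-1}\cong G_{i-1}\otimes K$$
form a quotient chain, which kills the framing. In the unframed case $G_0=0$, and (2.2) holds with $\tau=\nu(v)$.

If some $\psi_i\neq0$ then $G_i$ has positive rank. Since $0>\alpha_1>\dots>\alpha_\ell$, we get
$$\theta(Q)=\sum_{i=0}^{\ell-1}\Big(\delta(G_i\otimes K^{-i})+(\alpha_{i+1}-\tau)\operatorname{rank}G_i\Big)\ <\ \theta(G)+\delta(G_0)-\tau\operatorname{rank}G_0.$$
The right hand side is $\le0$ by (2.2), because either $G_0=0$, or $G_0\subseteq\mathcal O_S$ and $\tau>0$. This contradicts $\theta(Q)\ge0$. $\square$

In particular $W_w$ is quasi-smooth. Its virtual tangent bundle $N(V,V)$ has the same K-theory class as the one in [GT, Sections 4 and 5]. By Siebert's formula [Si, Theorem 4.6], its virtual cycle is the one in (1.2).

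**The trivial obstruction.** Let $\mathbb G=\operatorname{Spec}\operatorname{Sym}\big(H^2(\mathcal O_S)^*[1]\big)$.

**Lemma 2.6.** *For $u\ne0$ and $X$ as above there are equivalences*
$$\mathfrak M_u\cong\mathfrak M_u^\perp\times\mathbb G,\qquad(X\times\mathfrak M_u)^\perp\cong X\times\mathfrak M_u^\perp,\qquad R\mathcal Pic\cong\mathcal Pic\times\mathbb G,$$
*each inducing the identity on truncations.*

*Proof.* Exponentiating the tautological element of $H^2(\mathcal O_S)\otimes H^2(\mathcal O_S)^*$ gives a line bundle on $S\times\mathbb G$ whose Kodaira-Spencer map is the identity of $H^2(\mathcal O_S)$; compare [STV, Section 4.2]. Tensoring with it defines $\mathfrak M_u^\perp\times\mathbb G\to\mathfrak M_u$.

The composition of $T_{\mathbb G}\to T_{\mathfrak M_u}$ with the trace is multiplication by $r(u)\ne0$. So our map is an isomorphism on tangent complexes as well as on truncations, and hence is an equivalence. The same argument splits $R\mathcal Pic$.

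The resulting projection $\mathfrak M_u\to\mathfrak M_u^\perp$ induces $(X\times\mathfrak M_u)^\perp\to X\times\mathfrak M_u^\perp$. This is again an isomorphism on tangent complexes, since $T_{\mathbb G}$ is complementary to the fibre of the total trace. $\square$

**Strata.** A *$\Theta$-stratum* in $X$ is an open and closed substack of the stack of filtered objects $\operatorname{Map}([\mathbb A^1/\mathbb C^*],X)$ which maps to $X$ by a closed immersion. Its *centre* parametrises the associated graded objects. A finite $\Theta$-stratification is obtained by removing such strata one after another [HL, Section 2.1].

**Proposition 2.7.** *The stack $\mathfrak P^\tau_v$ has two finite $\Theta$-stratifications. Both are indexed by $v=u+w$, with $u=0$ or $\nu(u)=\tau$. Their strata parametrise extensions $0\to A\to E\to B\to0$, and their centres are respectively*
$$\{(A,B)\}=\mathfrak M_u\times\mathfrak P^{\tau-}_w\qquad\text{and}\qquad\{(A,B)\}=\mathfrak P^{\tau+}_w\times\mathfrak M_u.$$
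*Here $\mathfrak M_0$ is a point.*

*Proof.* By (2.2) and additivity, subchains with $\theta=0$ are closed under sums. For the first stratification let $A$ be the largest one. Then $A$ is zero or semistable of slope $\tau$, and $B=E/A$ lies in $\mathfrak P^{\tau-}$.

Similarly, subchains $A$ containing the framing with $\theta(E/A)=0$ are closed under intersection. For the second stratification take the smallest one. Then $A$ lies in $\mathfrak P^{\tau+}$, and $B$ is zero or semistable of slope $\tau$.

Conversely, additivity shows that any framed extension of either type, including the split one, satisfies (2.2) and has $A$ as its canonical subchain.

Let $\mathcal S_u\to\mathfrak P^\tau_v$ parametrise all subchains $A$ of class $u$ in the first case. In the second case let it parametrise all $A$ containing the framing with $E/A$ of class $u$. It is closed in a product of relative Quot schemes, so it is proper over $\mathfrak P_v^\tau$. By Lemma 2.3 finitely many $u$ occur.

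Fix $\rho$ and remove the closed images of the $\mathcal S_u$ with $r(u)>\rho$. Over the remaining open substack, any point of $\mathcal S_u$ with $r(u)=\rho$ is the canonical subchain. So $\bigsqcup_{r(u)=\rho}\mathcal S_u$ is injective on points there.

It is also unramified. A relative tangent vector is a map $A\to B$, which kills the framing in the second case. Its image has $\theta\ge0$ as a quotient of $A$, and $\theta\le0$ as a subchain of $B$. One of these inequalities is strict unless the map is zero.

Thus we have a closed immersion. By the converse above, its source is the open and closed substack of filtered objects with the framed piece in weight $0$ and the other piece, of class $u$, in weight $\pm1$. $\square$

The stack $(\mathfrak P_v^\tau)^\perp$ has the same truncation, so it has the same stratifications. Their centres are the $\perp$ versions of those above.

**Walls.** Fix $v$ and $\tau_0$. Call $w$ *relevant* if $v-w$ is a sum, possibly empty, of classes of semistable chains of slope $\ge\tau_0$. Apply Lemma 2.3 to $(v,\tau_0)$, and let $\tau_1<\dots<\tau_m$ be those slopes of the semistable summands which exceed $\tau_0$.

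**Lemma 2.8.** *For relevant $w$ we have $\mathfrak P_w^{\tau_j+}=\mathfrak P_w^{\tau_{j+1}-}$ for $0\le j<m$, and $\mathfrak P_w^{\tau_m+}=W_w$.*

*Proof.* Take a framed chain of class $w$ with $\nu_{\max}\le\nu_{\min}$. Suppose one of these two slopes is a finite $\tau>\tau_0$. Then the chain lies in a stratum of $\mathfrak P_w^\tau$ with $u\ne0$. Passing to the associated graded shows that $\tau$ is one of the $\tau_j$. The claims follow. $\square$

## 3. Comparison

**Finiteness.** Let $X$ be a quasi-smooth finite type open substack of the stack of chains or framed chains, or of its $\perp$ version. Call $X$ *finite* if every tautological complex (with $Y$ a point) has finite dimensional cohomology on $X$.

**Lemma 3.1.** *A product $X$ of finite stacks is cohomologically proper: for every $Y$ and every coherent sheaf $\mathcal G$ on the truncation of $X\times Y$, the complex $Rp_*\mathcal G$ is bounded and coherent.*

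*Proof.* Choose $m\gg0$ and pass to the frame bundles of the $\pi_*E_i(m)$. This presents the truncation of $X$ as $[U/G]$, with $G$ a product of general linear groups and $U$ quasi-affine over a product of Quot schemes. So the cohomological dimension is finite.

The scheme $U$ carries a tautological ample line bundle. Hence $\mathcal G$ is a quotient of the truncation $V^{\rm cl}$ of a bundle $V$ which is a sum of exterior products of tautological bundles and line bundles on $Y$. By the Künneth formula, $Rp_*V$ is coherent.

We use descending induction on $j$. Suppose $R^kp_*$ preserves coherence for all $k>j$. In the exact sequence
$$R^jp_*V\to R^jp_*V^{\rm cl}\to R^{j+1}p_*\big(V^{<0}\big),$$
the truncation $V^{<0}$ has finitely many coherent cohomology sheaves, all in negative degrees. So the last term is coherent, and hence so is the middle one. The sequence $R^jp_*V^{\rm cl}\to R^jp_*\mathcal G\to R^{j+1}p_*\ker(V^{\rm cl}\to\mathcal G)$ completes the induction. $\square$

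Thus finiteness depends only on the truncation. Moreover
$$\chi_Y(X,F)=\sum_i(-1)^i\big[Rp_*\big(F\otimes h^{-i}(\mathcal O_X)\big)\big]$$
depends on $F$ only through its restriction to the truncation. So we may use the equivalences of Lemma 2.6 without changing $F$. Since $\mathcal O_{\mathbb G}$ is an exterior algebra on $p_g(S)$ generators, *$\chi_Y$ vanishes on any product with a factor $\mathfrak M_u$, $u\neq0$, when $p_g(S)>0$.*

We use the following form of virtual non-abelian localisation. It is the quasi-smooth case of [HL, Theorem 1.1], applied to the local cohomology complex $R\Gamma_{\mathcal S}\mathcal O$.

**Theorem 3.2** (Halpern-Leistner). *Let $X$ be a quasi-smooth derived stack of finite type with affine diagonal. Let $\mathcal S\subseteq X$ be a $\Theta$-stratum with cohomologically proper centre $\mathcal Z$. Write $T_X|_{\mathcal Z}=T_{\mathcal Z}\oplus N_+\oplus N_-$, with $N_+$ tangent and $N_-$ normal to $\mathcal S$. For $F$ perfect on $X\times Y$, the complex $Rp_*R\Gamma_{\mathcal S}F$ is bounded and coherent, with class*
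$$\chi_Y\Big(\mathcal Z,\ F\otimes(-1)^{\operatorname{rank}N_-}\det N_-\otimes\operatorname{Sym}^\bullet N_-\otimes\operatorname{Sym}^\bullet N_+^\vee\Big).$$

For the strata of Proposition 2.7, (2.1) gives $N_+=N(B,A)$ and $N_-=N(A,B)$ in K-theory. So the factor multiplying $F$ is $\mathsf U(A,B)$. The same holds for the $\perp$ versions, since $H^2(\mathcal O_S)$ has weight zero.

**Proposition 3.3.** *The stacks $\mathfrak M_v$, and $\mathfrak P_v^{\tau\pm}$ for $\tau>0$, are finite.*

*Proof.* We induct on the rank, treating all stability data at once.

If $\tau>\nu(v)$ then every centre in Proposition 2.7 with $u\ne0$ has two factors of smaller rank. By Theorem 3.2, $\mathfrak P_v^{\tau-}$ is then finite if and only if $\mathfrak P_v^{\tau+}$ is. Start from the projective scheme $W_v$ and descend using Lemma 2.8. This shows $\mathfrak P_v^{\tau+}$ is finite for $\tau\ge\nu(v)$, and $\mathfrak P_v^{\tau-}$ is finite for $\tau>\nu(v)$. For other $\tau$ they are empty.

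For $\mathfrak M_v$, relabel and twist so that $\tau:=\nu(v)>0$ and $R\pi_*E_1$ is a vector bundle of positive rank. Its total space is $\mathfrak P_v^\tau$. The zero section is the stratum $u=v$ of the second stratification. The complement $X$ is made up of $\mathfrak P_v^{\tau+}$ and strata whose centres have factors of smaller rank, so $X$ is finite. The derived pushforward of $\mathcal O_X$ to $\mathfrak M_v$ has $\mathcal O$ as its weight zero summand. Hence $\mathfrak M_v$ is finite too. $\square$

**Wall crossing.** Scale the chain $E^a$ in (1.5), together with its framing if it has one, by $z_a$. Then $\mathsf U(E^a,E^b)$ is a Laurent series in $z_b/z_a$. Only terms of weight zero on every unframed factor contribute. The total weight is fixed, so this bounds all the symmetric powers. Thus (1.5) is well defined.

Applying Theorem 3.2 to both stratifications of $\mathfrak P_v^\tau$ gives, for $\tau>0$,
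$$\sum_{u+w=v}\big\langle\mathfrak M_u,\mathfrak P_w^{\tau-}\big\rangle=\sum_{u+w=v}\big\langle\mathfrak P_w^{\tau+},\mathfrak M_u\big\rangle,\tag{3.4}$$
where $u=0$ or $\nu(u)=\tau$.

This identity holds for $F$ of any weight. It also holds after multiplying all stacks by a fixed product of finite stacks, on which $F$ may depend. We call these extra factors *spectators*, and allow them in the rest of this section. Since $\mathsf U$ is multiplicative under direct sums in each argument, (3.4) may therefore be applied inside any longer bracket.

Finally, let $O=W_0$ be the zero framed chain. For unframed $E$ we have $N(O,E)=R\pi_*E_1$ and $N(E,O)=0$. So the weight zero part of $\mathsf U(E,O)$ is $1$, while all weights of $\mathsf U(O,E)$ are at least $\chi(E_1)$. If $F$ has weight zero and $\chi(E_1)>0$, this gives
$$\langle\mathfrak M_v,O\rangle=\chi_Y(\mathfrak M_v,F),\qquad\langle O,\mathfrak M_v\rangle=0,\tag{3.5}$$
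and likewise for $\mathfrak M_v^\perp$.

*Proof of (1.6).* Take $\tau_0=\nu(v)>0$ in Lemma 2.8. Form the sums
$$M_j=1+\sum_{\nu(u)=\tau_j}\mathfrak M_u,\qquad P_j^\pm=\sum_w\mathfrak P_w^{\tau_j\pm},\qquad W=\sum_wW_w.$$
We multiply them as noncommuting symbols, keep the words of total class $v$, and evaluate these by (1.5). By Lemma 2.3 only finitely many words are nonempty.

Equation (3.4) reads $M_jP_j^-=P_j^+M_j$. Lemma 2.8 gives $P_j^+=P_{j+1}^-$ and $P_m^+=W$. Hence
$$M_0P_0^-=M_1^{-1}\cdots M_m^{-1}\,W\,M_m\cdots M_1M_0.$$
On the left, $\mathfrak P_w^{\tau_0-}$ is empty when $\nu(w)=\tau_0$. So only $\langle\mathfrak M_v,O\rangle$ survives. On the right, expand each $M_j^{-1}$ as a geometric series. The terms with $w\ne0$ are those of (1.6), and the only term with $w=0$ is $\langle O,\mathfrak M_v\rangle$. Now apply (3.5). $\square$

*Proof of (1.7).* Since $p_g(S)>0$, the terms of (3.4) with $u\ne0$ vanish. So, in the presence of any spectators, each $\mathfrak P_w^{\tau_j\pm}$ with $w$ relevant may be replaced by $W_w$.

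By Proposition 2.4 we may also apply Theorem 3.2 to $(\mathfrak P_v^{\tau_j})^\perp$. Identifying the centres by Lemma 2.6 gives
$$\chi_Y\big((\mathfrak P_v^{\tau_j+})^\perp,F\big)-\chi_Y\big((\mathfrak P_v^{\tau_j-})^\perp,F\big)=\sum_{\nu(u)=\tau_j}\Big(\langle\mathfrak M_u^\perp,W_{v-u}\rangle-\langle W_{v-u},\mathfrak M_u^\perp\rangle\Big).$$
Sum over $0\le j\le m$. The left hand side telescopes to $\chi_Y(W_v^\perp,F)$. On the right, the term $u=v$ is $\chi_Y(\mathfrak M_v^\perp,F)$ by (3.5). $\square$

It remains to identify the first term of (1.7).

**Lemma 3.6.** *Suppose $W_v=S^{[0,n_1,\dots,n_q]}_{\beta_1,\dots,\beta_q}$ with $H.\beta_1>H.K$ and $\chi(E_1)>0$. For $F$ of weight zero,*
$$\chi_Y(W_v^\perp,F)=\chi_Y\Big(\operatorname{Pic}_{\beta_1}(S)\times S^{[n_1,\dots,n_q]}_{\beta_2,\dots,\beta_q},\ F\Big),$$
*where the space on the right has a quasi-smooth structure whose virtual cycle is $[\operatorname{Pic}_{\beta_1}(S)]$ times that of [GT].*

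*Proof.* Let $\mathfrak N$ be the stack of unframed torsion-free chains of class $v$ with $\phi_1,\dots,\phi_{q-1}$ nonzero. In (2.5) the trace gives $\omega=0$, and then $\psi_1=\psi_2=\dots=0$ in turn. So $\mathfrak N^\perp$ is quasi-smooth. It is a trivial $\mathbb C^*$-gerbe over the stated product. By (2.1) the virtual tangent bundle of that product is the one of [GT] plus $H^1(\mathcal O_S)$. Siebert's formula then identifies the virtual cycle.

Since $H.\beta_1>H.K$ we have $H^2(E_1)=0$. So the total space of $R\pi_*E_1$ over $\mathfrak N^\perp$ is quasi-smooth. It is a single $\Theta$-stratum with centre $\mathfrak N^\perp$. Its zero section is also a $\Theta$-stratum, with complement $W_v^\perp$. Theorem 3.2 gives
$$\langle\mathfrak N^\perp,O\rangle=\chi_Y(W_v^\perp,F)+\langle O,\mathfrak N^\perp\rangle,$$
and we conclude as in (3.5). $\square$

Each bracket in (1.6) or (1.7) is $\chi_Y$ of a tautological class on a product. Choose one factor $\mathfrak M_u$ or $\mathfrak M_u^\perp$ and regard the others as spectators. Take the weight zero part, relabel, twist by a sufficiently ample line bundle, and apply the formula again. The ranks decrease, so the process stops.

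By Lemma 3.6 it ends with tautological classes on products of nested Hilbert schemes, with one Picard factor when $p_g(S)>0$. These classes and the virtual tangent bundles depend only on the universal sheaves. They are therefore pulled back along the embeddings $\iota$ of (1.2). Virtual Riemann-Roch [FG] and (1.2) complete the proof of Theorem 1.

## 4. Surfaces with $p_g>0$

Assume $p_g(S)>0$, so that $\chi(\mathcal O_S)\ge0$. We work in $H^*(Y,\mathbb Q)$, omit $\operatorname{ch}$ from the notation, and allow nested Hilbert schemes as spectators.

Recall from [GT, Section 4] that $S_\beta$ embeds in a projective bundle over $\operatorname{Pic}_\beta(S)$, from which $\mathcal O(\mathcal D)$ is pulled back. We use the following facts from [DKO]; see also [GT, Section 6].

- The class of $[S_\beta]^{\rm vir}$ in the homology of this bundle is $\mathsf{SW}_\beta\cdot[\text{point}]$.
- If $\beta$ is basic then $\beta^2=\beta.K$, and $\beta$ and $K-\beta$ are both effective or zero.

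In particular $0\le H.\beta\le H.K$ for basic $\beta$, and there are finitely many basic classes. Call $w$ *basic* if all the curve classes $\beta_i$ of $W_w$ are basic.

**Lemma 4.1.** *Only basic $w$ contribute to the sum in (1.7).*

*Proof.* Apply Theorem 1 to the factor $\mathfrak M_u^\perp$, with $W_w$ as a spectator. The brackets become tautological integrals over products of projective schemes, one of which is $W_w$. By (1.2) and the first fact above, each integral is a multiple of $\prod_i\mathsf{SW}_{\beta_i}$. $\square$

Call $v$ *positive* if $r_1>0$, if $\deg_iv>0$ whenever $r_i>0$, and if $\chi(E_1)>(r_1-1)\chi(\mathcal O_S)$. Then (1.7) applies to $v$. So does Lemma 3.6, whenever $W_v$ is nonempty.

**Lemma 4.2.** *Let $v$ be positive, $w\ne0$ basic, and $u=v-w$. Suppose that $\mathfrak M_u$ is nonempty, or that all ranks of $u$ are positive. Then $u$ is positive, has nonzero rank at the same indices as $v$, and satisfies $\nu(u)>\nu(v)$.*

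*Proof.* For a chain $V$ of class $w$, the second fact above gives
$$\deg_iw\le0,\qquad\chi(V_1)=\chi(\mathcal O_S)-n_1\le\chi(\mathcal O_S).$$
So $\deg_iu>0$ whenever $r_i>0$. A torsion-free sheaf of rank zero vanishes, so $u$ has nonzero rank at these indices. Its first rank is $r_1-1$, and its first Euler characteristic exceeds $(r_1-2)\chi(\mathcal O_S)$. Finally $\deg u\ge\deg v>0$ and $r(u)<r(v)$. $\square$

*Proof of Theorem 2.* Twist by $mH$, with $m\gg0$, to make $v$ positive, and put $d=r_1$. By Lemma 4.2 we can iterate (1.7) without twisting again. Its first term vanishes while the first rank exceeds 1. Its sum vanishes once the first rank equals 1.

So the iteration ends in a sum over decompositions
$$v=w_1+\dots+w_d,$$
where $w_1,\dots,w_{d-1}$ are basic, all $W_{w_a}$ are nonempty, and $w_d$ has ranks $(1,\dots,1)$. Every $w_a$ has ranks $(1,\dots,1,0,\dots,0)$, so $r_1\ge\dots\ge r_\ell$. If $r_{i+1}<r_i$ then a chain $V$ of class $w_d$ has
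$$H.\big(c_1(V_{i+1})-c_1(V_i)\big)=(r_{i+1}-r_i)\,mH^2+O(1)<0.$$
This is impossible, since $V_i$ injects into $V_{i+1}$. So the sum is empty unless all ranks are equal, proving the first part.

Now let $v$ be any positive class with all ranks equal to $d\ge2$. By the first part, only $w$ of ranks $(1,\dots,1)$ contribute to (1.7). By Lemma 4.2 the condition on $\nu(u)$ is automatic.

Let $V$ and $E'$ be the universal chains on $W_w$ and $\mathfrak M_{v-w}^\perp$, and give $V$ weight $z_1$. Then $\mathsf U(V,E')$ and $\mathsf U(E',V)$ are the expansions, at $z_1=\infty$ and $z_1=0$ respectively, of the inverse of
$$D=\Lambda_{-1}\big(z_1^{-1}N(V,E')+z_1N(E',V)\big)^\vee.$$
The total weight is zero, so taking weight zero in $E'$ means taking the constant term in $z_1$. Thus (1.7) becomes
$$\chi_Y(\mathfrak M_v^\perp,F)=\sum_{w\text{ basic}}\chi_Y\Big(W_w\times\mathfrak M_{v-w}^\perp,\ \operatorname{Res}_{z_1}\frac{F(z_1V\oplus E')}{D}\Big).\tag{4.3}$$
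The residue is a tautological class of weight zero in $E'$. The class $v-w$ is positive, and (1.7) holds for it whether or not $\mathfrak M_{v-w}$ is empty. So we may repeat (4.3) with $z_2,\dots,z_{d-1}$. For the last factor we use (1.7) and Lemma 3.6.

By (1.3) the denominators multiply to $\Lambda_{-1}(T^m)^\vee$. The term $R\pi_*V_1^b$ appears once for each $a<b$, since at the $a$th step $V^a$ is framed and the later chains are not. The virtual tangent bundle of the resulting product is $T^f$, up to a trivial summand.

Apply virtual Riemann-Roch and (1.2), and replace each $[S_{\beta^a_i}]^{\rm vir}$ by $\mathsf{SW}_{\beta^a_i}$ times a point. At that point the Carlsson-Okounkov class differs from $-R\mathcal Hom_\pi(V^a_{i-1},V^a_i)$ by a trivial summand. This gives the stated formula. The sum is finite because $v$ and the $\beta^a_i$ determine each $\sum_an^a_i$. $\square$

## 5. Vafa-Witten invariants

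Fix a charge and a polarisation as in Theorem 3. A $\mathbb C^*$-fixed stable Higgs sheaf has the form
$$\mathcal E=\bigoplus_{i=1}^\ell E_i\otimes K^{-i}\otimes\mathfrak t^{-i}$$
for a chain $E$ with all terms nonzero [TT1].

Take $\gamma=-K/2$ and $\alpha_i=(0,-i\epsilon)$. At $\epsilon=0$ the slope $\nu$ orders subchains as the reduced Hilbert polynomial orders the corresponding Higgs subsheaves. Its values then lie in a lattice depending only on $r$. So for small $\epsilon>0$, Higgs stability implies stability of the chain. Conversely, semistability of the chain implies Higgs semistability, since Harder-Narasimhan filtrations are $\mathbb C^*$-invariant.

By hypothesis all these notions therefore agree. Thus $\mathfrak M_v^\perp$ is a $\mathbb C^*$-gerbe over a projective scheme $M_v$. The Vafa-Witten fixed locus is the union over $v$ of the fibres of
$$\det\mathcal E\colon M_v\to\operatorname{Pic}_{c_1}(S)$$
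over a fixed line bundle $L$.

*Proof of Theorem 3.* The Vafa-Witten virtual tangent bundle has class
$$R\mathcal Hom_\pi(\mathcal E,\mathcal E\otimes K\mathfrak t)_0-R\mathcal Hom_\pi(\mathcal E,\mathcal E)_0.$$
Its fixed part is $N(E,E)+R\pi_*\mathcal O$. This is also the class of the tangent complex of the derived fibre of $M_v$ over $L$, so the two virtual cycles agree by Siebert's formula.

The moving part $N^{\rm vir}$ is tautological. By Serre duality we may take $K_{\rm vir}^{1/2}$ to be $\det R\mathcal Hom_\pi(\mathcal E,\mathcal E)_0$ times a power of $\mathfrak t^{1/2}$. By virtual Riemann-Roch, the contribution of $v$ to the refined invariant [Th] is therefore $\chi_Y(\mathfrak M_v^\perp,F)$, where $Y$ is a point and
$$F=(\det\mathcal E)^*\mathcal O_{\{L\}}\otimes\frac{K_{\rm vir}^{1/2}}{\Lambda_{-1}(N^{\rm vir})^\vee}.$$
The map to the Picard scheme extends to the derived stack by Lemma 2.6. Expanding in $\mathfrak t^{1/2}$, each coefficient of $F$ is thus tautological of weight zero. This proves the first part.

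For the second, identify the cohomology of $S$ and $S'$. The $\mathsf{SW}_\beta$ are the gauge-theoretic Seiberg-Witten invariants [DKO, CK], with overall sign fixed by $\mathsf{SW}_0=1$. So they agree on the two surfaces. Let $\Lambda\subseteq H^2(S,\mathbb Q)$ be spanned by $c_1$ and the basic classes, which include $K$. It consists of algebraic classes on both surfaces.

By Theorem 2, a class $v$ contributes zero on both surfaces unless its ranks are equal and each $c_1(E_{i+1})-c_1(E_i)$ is a sum of basic classes. In that case all $c_1(E_i)$ lie in $\Lambda$.

Suppose $v$ is positive and apply Theorem 2. On the Picard factor of $Z$, the map $\det\mathcal E$ is a translate of multiplication by $\ell$. So integrating over that factor gives $\ell^{\,b_1(S)}$. What remains is an integral over $\prod S^{[n^a_i]}$ of characteristic classes of complexes $R\mathcal Hom_\pi(\mathcal I,\mathcal I'\otimes\xi)$, where $\xi$ is a monomial in $K$ and the $L^a_i$. By [EGL] and [GNY, Section 5], it depends only on $c_2(S)$ and the intersection numbers of $K$ and the $\beta^a_i$.

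It is therefore enough to make $v$ positive on both surfaces by twists with the same intersection numbers. We need rational divisor classes $A$ on $S$ and $A'$ on $S'$, both of positive degree, such that
$$A^2=A'^2>0,\qquad A.\lambda=A'.\lambda\quad\text{for all }\lambda\in\Lambda.$$
A common large and divisible multiple of them then does the job.

Let $\kappa$ be the pullback of the canonical class of the minimal model of $S$. It is numerically nonzero, has $\kappa^2\ge0$, and is basic by the blow-up formula [DKO]. So it is effective on both surfaces. By the Hodge index theorem, a divisor class of positive square on either surface has positive degree exactly when it pairs positively with $\kappa$.

If $\Lambda$ contains a class of positive square, take $A=A'$ to be that class, with the sign making $A.\kappa>0$. Otherwise the Hodge index theorem gives an orthogonal splitting $\Lambda=\mathbb Q\kappa\oplus\Lambda'$, with $\kappa^2=0$ and $\Lambda'$ negative definite. Choose $A\perp\Lambda'$ with $A.\kappa=1$, and add a multiple of $\kappa$ to make $A^2=1$. Choose $A'$ on $S'$ in the same way. $\square$
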